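\documentclass[12pt,a4paper,parskip=half,abstracton]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{kor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ddd}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}\newcommand{\sB}{\mathsf B}
\newcommand{\sN}{\mathsf N}\newcommand{\fA}{\mathfrak A}
\newcommand{\fT}{\mathfrak T}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\bX}{\bar X}\newcommand{\bG}{\bar G}
\newcommand{\eps}{\varepsilon}\newcommand{\one}{\mathbf 1}
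\newcommand{\Ktop}{K^{\mathrm{top}}}
\DeclareMathOperator{\ind}{ind}

\title{The Bost conjecture for \'etale groupoids and locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We show that the Bost assembly map is an isomorphism for all second countable Hausdorff \'etale groupoids and all second countable locally compact groups, for every unconditional completion and arbitrary $C^*$-coefficients. In particular, the $\ell^1$-version of the coarse Baum--Connes conjecture holds for every metric space of bounded geometry, and the $L^1$-version of the Baum--Connes conjecture holds for every foliation with Hausdorff holonomy groupoid.
\end{abstract}
\tableofcontents

\section{Introduction}

In this paper we prove an isomorphism conjecture which applies at once to coarse spaces, foliations and locally compact groups, and we prove it without geometric hypotheses.

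Coarse homology theories are a standard tool for the study of assembly maps. With the isomorphism conjectures in view, Bunke and Cisinski \cite{BC} lifted equivariant coarse $K$-homology to non-commutative motives. They observed that the descent principle, the usual passage from coarse spaces to groups, did not seem to apply to their theory. Even where descent applies it only yields injectivity, and its coarse input is usually derived from an assumption such as finite asymptotic dimension. For $C^*$-algebras some assumption is necessary: the coarse assembly map of a space of bounded geometry need be neither surjective \cite{HLS} nor injective \cite{OAc}. We will see that for completions of $\ell^1$-type one needs neither descent nor an assumption.

Groups and coarse spaces are both described by groupoids. For a groupoid $G$, an unconditional completion $\cA(G)$ of $C_c(G)$, and a $G$-$C^*$-algebra $A$, Lafforgue \cite{Laf02,Laf07} constructed an assembly map
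\begin{equation}\label{mu}
\mu_{\cA}:\Ktop_*(G;A)\to K_*(\cA(G,A))\ .
\end{equation}
The main example is the involutive algebra $L^1(G)$, through whose $K$-theory the Baum--Connes assembly map factors. The Bost conjecture predicts that \eqref{mu} is an isomorphism, see \cite[Sec.~6.1.2]{GJV} for locally compact groups and \cite{ParI} for groupoids. Lafforgue proved it for a-T-menable groups, for closed subgroups of reductive groups, for groups acting properly on strongly bolic spaces, and for certain hyperbolic groupoids. Inheritance results can be found in \cite{BEL,ParI,ParO}.

We prove the following.

\begin{theorem}[Theorem \ref{main}]
Let $G$ be a second countable, locally compact Hausdorff \'etale groupoid, or a second countable locally compact group. Then \eqref{mu} is an isomorphism for every unconditional completion and every separable $G$-$C^*$-algebra $A$.
\end{theorem}

\begin{ex}
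In Section \ref{appl} we deduce three statements.
\begin{enumerate}
\item For every metric space of bounded geometry, coarse $K$-homology is the $K$-theory of the $\ell^1$-completion of the algebra of controlled operators. This includes expanders and the spaces of \cite{OAc}.
\item The $L^1$-assembly map of a foliation with Hausdorff holonomy groupoid is an isomorphism.
\item Every second countable locally compact group with the rapid decay property satisfies the Baum--Connes conjecture with trivial coefficients.
\end{enumerate}
\end{ex}

In Section \ref{euler} we reduce the theorem to the vanishing of an Euler class attached to a field of Hilbert spaces $H$. An almost invariant unit vector would make this class vanish, but in general there is none. In Section \ref{paths} we therefore let the vector $\eta$ depend on a point in a contractible space of paths. The de Rham complex of this space has a parametrix $h$. In Section \ref{iso} we show that the Euler class vanishes once the product of $\|h\|$ with the trace norm of the derivative of $\eta$ is small.

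The natural choice of $\eta$ only makes this product bounded. The decisive step is Proposition \ref{eta}. Paths of length $L$ give a subset of $H$ which has metric entropy $O(L)$ even at the scale $L^{-1/2}$, and such a set can be deformed by an equivariant map whose derivative has trace norm $o(L)$.

\begin{rem}
The closest earlier work is the proof of the $\ell^1$-Bass conjecture for discrete groups \cite{OAb}, which is a statement about traces. Step functions with moving jump times, time averages of exponentially weighted distributions, telescoping over scales, and the reduction to exponentially decaying idempotents all occur there. Exponential smoothing goes back to Gromov \cite{Gro}, and the use of small exponential weights to \cite{Laf02}. Section \ref{euler} is a variant of the construction of Higson and Kasparov \cite{HK}, which Tu extended to groupoids \cite{Tu}. Gaining control by a transfer to a contractible space is the strategy of \cite{BLR}. Our rounding argument is Maurey's empirical method \cite{Pis}, and the average over temperatures in Proposition \ref{eta} is modelled on the relation between information and estimation error in \cite{GSV}.
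\end{rem}

\begin{rem}
The theorem concerns topological $K$-theory. It does not settle the motivic isomorphism conjecture mentioned in \cite{BC}. We also do not treat non-Hausdorff groupoids or general non-\'etale ones. For almost connected groups we rely on the results of Kasparov and Lafforgue.
\end{rem}

\section{The Bost assembly map}

\subsection{Unconditional completions}

Throughout, $G$ is as in the theorem. We speak of the \emph{\'etale case} and the \emph{group case}. We use counting measures in the first case and a left Haar measure in the second. Let $X$ be the unit space and $r$ the range map. If $X$ is not compact, we adjoin a unit at infinity and no other arrow. This gives an \'etale groupoid $\bG$ with compact unit space $\bX$. Otherwise we put $\bG:=G$ and $\bX:=X$.

By an \emph{algebra} we mean a $C^*$-algebra $A$ with an action of $\bG$. Its fibres are denoted by $A_x$. The $G$-$C^*$-algebras are the algebras with zero fibre at infinity. In the \'etale case an action is the same as a compatible family of isomorphisms between ideals, indexed by the open bisections. The symbol $\otimes$ stands for the maximal tensor product over $\bX$. It is exact in each variable.

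\begin{ddd}
An unconditional completion $\cA(G)$ is the completion of the convolution algebra $C_c(G)$ in a submultiplicative norm such that $|f|\le|f'|$ implies $\|f\|_\cA\le\|f'\|_\cA$.
\end{ddd}

For a bounded function $f\ge0$ of compact support we let $\|f\|_\cA$ be the infimum of the norms of its majorants in $C_c(G)$. The Banach algebra $\cA(G,A)$ is the completion of the compactly supported continuous sections $a$ of $r^*A$ over $G$ in the norm $\|g\mapsto\|a(g)\|\|_\cA$. We set
$$\cH_*(A):=K_*(\cA(G,A))\ .$$
We will also use $\cA^+(G,A):=\cA(G,A)\oplus A$ with the sum norm, where $A$ acts on the first summand by multipliers. It is a split extension of $A$, and it is unital if $A$ is.

\begin{lem}\label{exact}
The functor $\cH_*$ is homotopy invariant, sends extensions to long exact sequences, and commutes with closures of increasing unions of ideals.
\end{lem}
\begin{proof}
A homotopy of equivariant homomorphisms induces a homotopy of the completions. Let $I$ be an ideal in $A$, let $a$ be a compactly supported section, and let $f$ in $C_c(G)$ majorize the norm of its image modulo $I$. Choose $\chi$ in $C_c(G,[0,1])$ equal to $1$ near the support of $a$. By upper semicontinuity of the norm and a partition of unity, for each $\eps>0$ there is a section $a'$ of $r^*I$ with $\|a(g)-a'(g)\|\le f(g)+\eps\chi(g)$. Hence $\cA(G,A)/\cA(G,I)=\cA(G,A/I)$. The last assertion follows from the continuity of $K$-theory.
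\end{proof}

A separable $G$-$C^*$-algebra is \emph{weakly contractible} if it is zero in equivariant $KK$-theory after restriction to every proper open subgroupoid (\'etale case), or to every compact subgroup (group case). This property is preserved by tensoring with separable algebras. We use the following known results.

\begin{theorem}\label{known}
Consider separable $G$-$C^*$-algebras.
\begin{enumerate}
\item The functor $\cH_*$ factors through $KK^G$, the map $\mu_\cA$ is natural on $KK^G$, and $\mu_\cA$ is an isomorphism for proper algebras \cite[Sec.~1.6, 1.7]{Laf02}, \cite[Sec.~1]{Laf07}.
\item The functor $\Ktop_*(G;-)$ on $KK^G$ is homological, preserves countable sums, and vanishes on weakly contractible algebras. Every $A$ belongs to an exact triangle $A'\to A\to\sN$, with $\sN$ weakly contractible and $A'$ in the localizing subcategory generated by proper algebras \cite{MN,BP}.
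\end{enumerate}
\end{theorem}

Call a separable algebra \emph{elementary} if it is an equivariant $C_0(S)$-algebra, where $S$ is a proper $\bG$-space (\'etale case), or a countable discrete $G$-set with almost connected stabilizers (group case).

\begin{lem}\label{elem}
If $\sN$ is weakly contractible and $E$ is elementary, then $\cH_*(\sN\otimes E)=0$.
\end{lem}
\begin{proof}
In the \'etale case $\sN\otimes E$ is proper and weakly contractible, so Theorem \ref{known} applies.

In the group case we can assume that $S=G/G'$ with $G'$ open and almost connected. Let $\sN'$ be the fibre of $\sN\otimes E$ at the trivial coset. Then $\cA(G',\sN')$, formed with the restricted norm, is a full corner of $\cA(G,\sN\otimes E)$, and so has the same $K$-theory \cite{ParM}.

Kasparov's $\gamma$-element of $G'$ factors through an algebra induced from a compact subgroup. It therefore acts by zero on $K_*(\cA(G',\sN'))$. On the other hand, it is pulled back from the semisimple quotient of $G'$ by its amenable radical \cite[Sec.~5]{Kas}. For this quotient, Lafforgue connects it to $1$ through Banach representations of arbitrarily small exponential growth \cite[Sec.~2]{Laf02}. These homotopies pull back to $G'$, so the element acts by the identity \cite[Sec.~1.5]{Laf02}.
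\end{proof}

\subsection{The vertex space}

\begin{lem}\label{vertex}
There exist a second countable Hausdorff $\bG$-space $V$, \'etale over $\bX$, a continuous section $o:\bX\to V$, and a continuous invariant family of metrics $|vw|$ on the fibres $V_x$, such that:
\begin{enumerate}
\item $\sum_{w\in V_x}e^{-|vw|/2}\le2$ for all $v$ in $V_x$.
\item For every $c$ the first projection $\{(v,w)\mid |vw|\le c\}\to V$ is proper.
\item For $k\ge1$, the space $V^{(k)}$ of $k$-element subsets of the fibres is proper (\'etale case), or discrete with almost connected stabilizers (group case).
\end{enumerate}
\end{lem}
\begin{proof}
In the \'etale case let $V:=\bG$, with $o$ the unit section. Choose functions $f_1,f_2,\dots$ in $C_c(G\setminus X,[0,1])$, supported in bisections and without common zero. Define $w$ on $G\setminus X$ by
$$e^{-w(g)/2}=\sum_j2^{-j-2}\big(f_j(g)+f_j(g^{-1})\big)\ .$$
Then $w\ge1$ is continuous, proper and symmetric, and the sum of $e^{-w/2}$ over a fibre is at most $1/2$. Let the distance between $g$ and $g'$ be the minimum of $\sum w(g_i)$ over all factorizations $g^{-1}g'=g_1\cdots g_n$ into non-units. It is upper semicontinuous because $G$ is \'etale. It is lower semicontinuous, and satisfies (2), because the factorizations of bounded weight form a compact set. Property (1) follows by summing a geometric series, and (3) holds since $\bG$ acts properly on itself.

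In the group case let $G'$ be the preimage of a compact open subgroup of the component group of $G$, and put $V:=G/G'$. The group $G$ has countably many orbits on unordered pairs of distinct points of $V$. Each is the edge set of a graph of finite degree $n_j$. Give its edges a length $w_j\ge1$ such that $\sum n_je^{-w_j/2}\le1/2$, and take the path metric. The stabilizer of a non-empty finite subset is open and has compact component group.
\end{proof}

For $g$ in $\bG$ let $|g|$ be the distance between $o$ and $go$. This function is continuous and subadditive.

\subsection{The index}

Let $\cR$ be a unital Banach algebra. A bounded map between Banach right $\cR$-modules is called \emph{finite} if it factors by bounded module maps through some $\cR^n$. It is called \emph{Fredholm} if it is invertible modulo finite maps.

\begin{lem}\label{index}
A Fredholm map $F$, regarded as a two-term complex of $\cR$-modules, is perfect. Its Euler characteristic $\ind F$ in $K_0(\cR)$ is locally constant in $F$.
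\end{lem}
\begin{proof}
Choose $F'$ such that $k_0:=1-F'F=a_0b_0$ and $k_1:=1-FF'=a_1b_1$ factor through finitely generated free modules. The chain map $(k_0,k_1)$ is homotopic to the identity. Its square factors through the complex with differential $b_1Fa_0$, by the chain maps $(b_0,b_1k_1)$ and $(k_0a_0,a_1)$. So $F$ is a retract, up to homotopy, of a perfect complex.

The Euler characteristic is additive for short exact sequences, and hence for compositions. It does not change if we add a finite map $ab$. Indeed, the complex $F+ab$ is equivalent to $\left(\begin{smallmatrix}F&a\\-b&1\end{smallmatrix}\right)$, which has a filtration whose quotients are $F$ and two copies of a free module in adjacent degrees. If $F_1$ is close to $F$, then $F'F_1$ and $F_1F'$ are sums of an invertible and a finite map. Thus $F_1$ is Fredholm and $\ind F_1=-\ind F'=\ind F$.
\end{proof}

The index of an odd operator on a graded module is the index of its component from the even to the odd part.

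\section{An Euler class}\label{euler}

\subsection{The Bott--Dirac operator}

Put $H_x:=\ell^2(V_x;\R)$, and let $\cF_x$ be the tensor product of the symmetric and the antisymmetric Fock space of $H_x\otimes\C$. These spaces form continuous $\bG$-fields over $\bX$. A dense submodule of $\cF$ consists of the compactly supported continuous functions, with the appropriate symmetries, on fibre powers of $V$. We compute with unbounded operators on this submodule.

Let $\cK$ be the algebra of compact operators on $\cF$, let $q$ be the vacuum projection, and let $\gamma$ be the parity of the antisymmetric degree. We write $a(u)$ and $\psi(u)$ for the bosonic and fermionic annihilation operators, and $a_v,\psi_v$ if $u$ is the basis vector at $v$. The operator $c(u):=\psi(u)+\psi(u)^*$ is odd and has square $\|u\|^2$. For a continuous real function $\alpha$ on $V$ we have
\begin{equation}\label{square}
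\sB(\alpha):=\sum_v\alpha(v)(a_v^*\psi_v+a_v\psi_v^*)\ ,\qquad
\sB(\alpha)^2=\sum_v\alpha(v)^2(a_v^*a_v+\psi_v^*\psi_v)\ .
\end{equation}
For $t\ge1$ we set
$$\alpha_t(v):=t^{-1}(1+t^{-1}|ov|)\ ,\quad \sB_t:=\sB(\sqrt{\alpha_t})\ ,\quad \rho_t:=(1+\sB_t^2)^{-1/2}\ ,\quad b_t:=\sB_t\rho_t\ .$$
By \eqref{square}, $\sB_t^2$ is multiplication by a continuous function, which is proper by Lemma \ref{vertex}. So $\sB_t$ is self-adjoint and regular with compact resolvent. Furthermore $\sB_tq=0$ and $\sB_t^2\ge(1-q)/t$.

If $|\alpha'-\alpha|\le\eps|\alpha|$, then \eqref{square} gives $(\sB(\alpha')-\sB(\alpha))^2\le\eps^2\sB(\alpha)^2$. For every $y>0$ the resolvents of $y\sB(\alpha)$ and $y\sB(\alpha')$ at $\pm i$ then differ by at most $\eps$. For $\sB_t$ and its translate by $g$ we can take $\eps=|g|/t$. It follows for $f$ in $C_0(\R)$ that $f(y\sB_t)$ is norm continuous in $t$, and that
\begin{equation}\label{asinv}
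\lim_{t\to\infty}\|gf(y\sB_t)g^{-1}-f(y\sB_t)\|=0\ ,
\end{equation}
uniformly for $y>0$ and for $g$ in compact sets.

Let $u,u'$ be in $C_c(V,\R)$, and put $z_t(u):=b_tc(u)+c(u)b_t$.

\begin{lem}\label{comm}
The commutators $[\rho_t,c(u)]$ and $[z_t(u),c(u')]$ have norm $O(1/t)$.
\end{lem}
\begin{proof}
We have $[\sB_t^2,c(u)]=\psi(\alpha_tu)^*-\psi(\alpha_tu)=O(1/t)$. The formula $\rho_t=\frac2\pi\int_0^\infty(1+y^2+\sB_t^2)^{-1}dy$ then gives $\rho_t^{-1}[\rho_t,c(u)]=O(1/t)$. The operator
$$Z:=\sB_tc(u)+c(u)\sB_t=a(\sqrt{\alpha_t}u)+a(\sqrt{\alpha_t}u)^*$$
commutes with $c(u')$. Since $z_t(u)=Z\rho_t+\sB_t[\rho_t,c(u)]$, the family $Z\rho_t$ is bounded, and
$$[z_t(u),c(u')]=Z\rho_t\cdot\rho_t^{-1}[\rho_t,c(u')]+O(1/t)=O(1/t)\ .\qedhere$$
\end{proof}

\subsection{Reduction to the Euler class}

For an algebra $B$ let $\fT B$ be the algebra of bounded continuous functions $[1,\infty)\to B$. In the group case we only admit those functions on which $G$ acts continuously. We put $\fA B:=\fT B/C_0([1,\infty),B)$.

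Let $D$ be the subalgebra of $\fA\cK$ generated, over $C(\bX)$, by the classes of $f(\sB_t)$, $\gamma f(\sB_t)$ and $c(u)f(\sB_t)$, for $f$ in $C_0(\R)$ and $u$ in $C_c(V,\R)$. In the group case these functions are fixed by open subgroups. By \eqref{asinv}, $D$ is a separable invariant subalgebra. By Lemma \ref{comm}, the class $\rho$ of $\rho_t$ is central and strictly positive in $D$. We obtain multipliers $\gamma$, $b$, $c(u)$ and $z(u)$ of $D$. The first two are invariant, the last two are equivariant in $u$, and $b^2=1-\rho^2$. The multiplier $z(u)$ is central: it commutes with $\gamma$, with $c(u')$ by Lemma \ref{comm}, and with $b$ because $b^2$ is central.

Let $P$ be the ideal generated by all $z(u)D$, and put $Q:=D/P$. On $Q$ we have
\begin{equation}\label{anti}
bc(u)+c(u)b=0\ .
\end{equation}
We write $\widetilde D$ for the split extension of $C(\bX)\otimes\C[\gamma]$ by $D$, and define $\widetilde Q$ in the same way. The algebra $\widetilde D$ contains the invariant projections
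$$p_\pm:=(1\pm\gamma)/2\ ,\qquad p:=(\rho+b)p_+(\rho+b)=p_-+\gamma\rho^2+b\rho\ .$$
The homomorphisms $a\mapsto a\otimes p$ and $a\mapsto a\otimes p_-$ agree modulo $A\otimes D$. Their difference therefore induces a map $\beta:\cH_0(A)\to\cH_0(A\otimes D)$.

\begin{ddd}
The \emph{Euler class} is the composition
$$\mathrm{eu}:\cH_0(A)\xrightarrow{\beta}\cH_0(A\otimes D)\to\cH_0(A\otimes Q)\ .$$
\end{ddd}

Let $\sN$ be weakly contractible.

\begin{prop}\label{inj}
The map $\mathrm{eu}:\cH_0(\sN)\to\cH_0(\sN\otimes Q)$ is injective.
\end{prop}
\begin{proof}
We first show that $\beta$ is injective. Since $C_0([1,\infty),B)$ is contractible, Lemma \ref{exact} and evaluation at $t=1$ give a map
$$\cH_0(\sN\otimes\fA B)\cong\cH_0(\sN\otimes\fT B)\to\cH_0(\sN\otimes B)\ ,$$
which is natural in $B$. Replace $\sB_t$ by $\sB_t/s$ in the formula for $p$. As $s\to0$ the resulting projection converges to $p_-+q$, locally uniformly in $t$. By \eqref{asinv} we obtain an invariant projection over $\fA C([0,1],\cK)$. Naturality and homotopy invariance now show that
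$$\cH_0(\sN)\xrightarrow{\beta}\cH_0(\sN\otimes D)\to\cH_0(\sN\otimes\fA\cK)\to\cH_0(\sN\otimes\cK)$$
is induced by $a\mapsto a\otimes q$. This homomorphism is a $KK^G$-equivalence.

It remains to show that $\cH_*(\sN\otimes P)=0$. Let $Z$ be the spectrum of the central subalgebra of $D$ generated by $C(\bX)\rho$ and the elements $z(u)\rho$. Then $D$ is an equivariant $C_0(Z)$-algebra. A point $\zeta$ of $Z$ over $x$ defines a functional $u\mapsto z(u)(\zeta)$ of norm at most $2$ on $H_x$, and so a vector $w_\zeta$ in $H_x$. The function $(\zeta,v)\mapsto w_\zeta(v)$ is continuous and invariant. The ideal $P$ corresponds to the open set where $w_\zeta\ne0$.

Let $U_{\eps,k}$ be the open set of those $\zeta$ for which $|w_\zeta(v)|>\eps$ holds for at least $k$ vertices $v$. It is empty for $k>4/\eps^2$. On $U_{\eps,k}\setminus U_{\eps,k+1}$ the set of these vertices defines a continuous equivariant map to $V^{(k)}$. So the ideal corresponding to $U_{\eps,1}$ is a finite extension of elementary algebras. These ideals exhaust $P$ as $\eps\to0$, and we conclude by Lemmas \ref{exact} and \ref{elem}.
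\end{proof}

\section{A Fredholm complex on the space of paths}\label{paths}

All constructions in this section are fibrewise over $\bX$, and all estimates are uniform in the fibre.

\subsection{Paths}

A \emph{cell} is a tuple $\sigma=(v_0,\dots,v_n)$ of points in one fibre $V_x$, with repetitions allowed. We put
$$l_i:=1+|v_{i-1}v_i|\ ,\qquad \ell=\ell(\sigma):=l_1+\dots+l_n\ge n\ .$$
Let $\Delta^n:=\{0\le\tau_1\le\dots\le\tau_n\le1\}$, and set $\tau_0:=0$, $\tau_{n+1}:=1$. We think of $(\sigma,\tau)$ as the step function which has the value $v_i$ between the times $\tau_i$ and $\tau_{i+1}$. The space $Y_x$ is glued from the simplices $\{\sigma\}\times\Delta^n$ by deleting $v_i$ on the face $\tau_i=\tau_{i+1}$. For $0\le s\le1/2$ we define $\varphi_s:Y_x\to Y_x$ by
$$\varphi_s(\sigma,\tau):=\big((v_0,\dots,v_n,o),\ ((\tau_1-s)_+,\dots,(\tau_n-s)_+,1-s)\big)\ .$$
This map shifts a path to the left and continues it by the base point. We have $\varphi_0=\mathrm{id}$.

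Fix a smooth function $F:\R\to[0,1]$ which is $1$ on $(-\infty,0]$ and $0$ on $[1/4,\infty)$. Fix also a probability density $\varpi=f^4$, with $f$ smooth and supported in $[0,1/4]$. For a cell $\sigma$, an arbitrary $\tau$ in $\R^n$, and $w$ in $V_x$ we define
\begin{gather*}
U_a(w):=|v_0w|+\sum_{i=1}^nF(\tau_i-a)\big(|v_iw|-|v_{i-1}w|\big)\ ,\qquad
\Phi_a:=e^{-U_a}/\|e^{-U_a}\|_{\ell^2}\ ,\\
\xi(\sigma,\tau)(w):=\Big(\int\varpi(a)\Phi_a(w)^2\,da\Big)^{1/2}\ .
\end{gather*}
Since $U_a(w)$ differs from $|v_0w|$ by at most $\ell$, the vector $\xi(\sigma,\tau)$ is a unit vector with
\begin{equation}\label{decay}
0<\xi(\sigma,\tau)(w)\le e^{2\ell-|v_0w|}\ .
\end{equation}
Every $\tau$-derivative of $\xi$ is bounded pointwise by a multiple of $\xi$, which only depends on $\ell$ and the order. By Lemma \ref{vertex}, $\xi$ and its $\tau$-derivatives are thus continuous maps to the field $H$. The formulas are compatible with the gluing, so $\xi$ is an equivariant map $Y\to H$. Jumps before time $0$ only affect the initial vertex, and jumps after time $1/2$ have no effect. With $\one:=(1,\dots,1)$ we therefore have
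\begin{equation}\label{shift}
\xi(\varphi_s(\sigma,\tau))=\xi(\sigma,\tau-s\one)\ .
\end{equation}

We consider the vector fields $\partial_i:=l_i^{-1}\partial/\partial\tau_i$ for $1\le i\le n$, and $\partial_0:=\sum_i\partial/\partial\tau_i$.

\begin{lem}\label{deriv}
There is an absolute constant $C_1$ such that $\|\partial_i\xi\|\le C_1$ and $\|\partial_0\partial_i\xi\|\le C_1$ on $\R^n$, for all cells and all $0\le i\le n$.
\end{lem}
\begin{proof}
For $i\ge1$ we have $|\partial_iU_a|\le\|F'\|_\infty$. So $\zeta_i:=\partial_i\log\Phi_a(w)^2$ is bounded by $4\|F'\|_\infty$. A simultaneous shift of the times can be moved to the density:
$$\xi(\sigma,\tau+s\one)(w)^2=\int\varpi(a+s)\Phi_a(w)^2\,da\ .$$
Fix $w$, and let $\langle-\rangle$ be the mean for the probability measure proportional to $\varpi(a)\Phi_a(w)^2da$. Put $\zeta_0:=\varpi'/\varpi$. At $w$ we get $\partial_i\xi=\frac12\xi\langle\zeta_i\rangle$ for all $i\ge0$, and for $i\ge1$
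$$\partial_0\partial_i\xi=\xi\big(\tfrac12\langle\zeta_0\zeta_i\rangle-\tfrac14\langle\zeta_0\rangle\langle\zeta_i\rangle\big)\ ,\qquad
\partial_0^2\xi=\xi\big(\tfrac12\langle\varpi''/\varpi\rangle-\tfrac14\langle\zeta_0\rangle^2\big)\ .$$
All these expressions are bounded by a constant times $\xi\langle\zeta\rangle$, where $\zeta:=1+\zeta_0^2+|\varpi''/\varpi|$. By Jensen's inequality and $\|\Phi_a\|=1$ we have $\sum_w\xi(w)^2\langle\zeta\rangle^2\le\int\varpi\zeta^2$. The integral is finite because $\varpi=f^4$.
\end{proof}

\subsection{Reducing the trace norm}

We write $\|-\|_1$ for the trace norm, and $D$ for the derivative in $\tau$ or in $H_x$.

\begin{prop}\label{eta}
Let $\eps>0$. For all sufficiently large integers $L$ there is an equivariant map $\eta:Y\to H$, continuous together with its $\tau$-derivatives, such that:
\begin{enumerate}
\item $\|\eta\|\le1$ everywhere, and $\|\eta\|\ge1/2$ on the cells with $\ell\le L$.
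\item At every point $D\eta=K\circ D\xi$ for an operator $K$ on $H_x$ with $\|K\|_1\le\eps L$.
\end{enumerate}
\end{prop}

We first construct a net. Let $T_n$ be the set of vectors in $\R^n$ with coordinates $(a_i+b_i/k_i)/L$, for integers satisfying
$$0\le a_1\le\dots\le a_n\le L\ ,\qquad k_i\ge1\ ,\qquad \textstyle\sum_i k_i\le2L\ ,\qquad 0\le b_i\le k_i\ .$$
It is empty unless $n\le2L$, and $|T_n|\le2^{3L}\cdot2^{2L}\cdot2^{2L}$. Let $J_x$ be the set of pairs $j=(\sigma,\tau')$ with $\sigma$ a cell over $x$ and $\tau'$ in $T_n$. We put $p_j:=\xi(\sigma,\tau')$ and $\vartheta_j:=\min(1,(2-\ell(\sigma)/L)_+)$.

\begin{lem}\label{net}
We have $\sum_{j\in J_x}\vartheta_j\langle z,p_j\rangle^2\le e^{18L}\|z\|^2$ for all $z$ in $H_x$. If $\ell(\sigma)\le L$ and $\tau\in\Delta^n$, then there is $j$ with $\vartheta_j=1$ and $\|\xi(\sigma,\tau)-p_j\|^2\le C/L$, where $C$ is an absolute constant.
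\end{lem}
\begin{proof}
The sum of $e^{-\ell}$ over the cells with given $v_0$ is at most $\sum_n(2/e)^n\le4$. So at most $4e^{2L}2^{7L}$ indices with $\vartheta_j\ne0$ have a given first vertex. The kernel $e^{-|vw|}$ has norm at most $2$ on $H_x$ by the Schur test. By \eqref{decay} the sum is therefore at most $16e^{10L}2^{7L}\|z\|^2\le e^{18L}\|z\|^2$.

For the second assertion let $k_i:=\lceil l_i\rceil$. Round each $\tau_i$ independently and at random to a neighbouring point $\tau_i'$ of $(Lk_i)^{-1}\Z$, in such a way that $\tau_i'$ has expectation $\tau_i$. Then $\tau'\in T_n$. The resulting change $\Theta$ of $U_a(w)$ is a sum of $n\le L$ independent terms. Each is bounded by $\|F'\|_\infty/L$, and has expectation at most $\|F''\|_\infty/L^2$ in absolute value. Hence $\Theta=O(1)$ and $\mathbb E\,\Theta^2=O(1/L)$, and so $\mathbb E(e^{-\Theta}-1)^2=O(1/L)$.

Multiplying by $\Phi_a(w)^2$, summing over $w$ and normalizing, we get $\mathbb E\|\Phi_a'-\Phi_a\|^2=O(1/L)$, where $\Phi'_a$ is formed with $\tau'$. By the triangle inequality in $L^2(\varpi\,da)$,
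$$\|\xi(\sigma,\tau')-\xi(\sigma,\tau)\|^2\le\int\varpi(a)\|\Phi_a'-\Phi_a\|^2da\ .$$
So some outcome $\tau'$ satisfies the required bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{eta}]
Put $\Lambda:=18L$ and fix an integer $m\ge1$. For $z$ in $H_x$ and integers $\beta\ge2$ we set
$$a_j:=\langle z,p_j\rangle\ ,\qquad Z_\beta(z):=\sum_j\vartheta_ja_j^\beta\ ,\qquad
\Psi_\beta(z):=Z_\beta(z)^{-1}\sum_j\vartheta_ja_j^\beta\,p_j\ .$$
By Lemma \ref{net} both sums are continuous polynomials in $z$. Let $\beta_i:=12\Lambda\cdot2^i$. Choose a smooth $\chi:\R\to[0,1]$, supported in $(-2,\infty)$, with $\chi=1$ on $[-1,\infty)$ and $|\chi'|\le2$. We define
$$\Psi:=\chi\big(\Lambda^{-1}\log Z_{\beta_m}\big)\cdot\frac1m\sum_{i=1}^m\Psi_{\beta_i}\ ,\qquad \eta:=\Psi\circ\xi\ .$$
The map $\Psi$ is smooth and equivariant, and $\|\Psi\|\le1$. For $z=\xi(\sigma,\tau)$ the sums and their $\tau$-derivatives converge locally uniformly, by \eqref{decay} and Lemma \ref{vertex}. This gives the asserted continuity.

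We estimate $D\Psi$ at a unit vector $z$ with positive entries, so that $0<a_j\le1$. We can assume that $Z_{\beta_m}>e^{-2\Lambda}$. The function $\beta\mapsto\log Z_\beta$ is convex, non-increasing and at most $\Lambda$. Hence the numbers $d_i:=\log Z_{\beta_{i-1}}-\log Z_{\beta_i}$ are non-negative and satisfy $\sum_{i=1}^md_i\le3\Lambda$. For $\beta=\beta_i$ with $i\ge1$, convexity gives
\begin{equation}\label{ratio}
\log(Z_{\beta-2}/Z_\beta)\le4d_i/\beta\le1/2\ .
\end{equation}
Let $\pi_j:=\vartheta_ja_j^\beta/Z_\beta$. Since $\sum_j\pi_j(p_j-\Psi_\beta)=0$, we can write
$$D\Psi_\beta(u)=\beta\sum_j\pi_j\,\langle u,a_j^{-1}p_j-z\rangle\,(p_j-\Psi_\beta)\ .$$
We have $\|a_j^{-1}p_j-z\|^2=a_j^{-2}-1$, and
$$\sum_j\pi_j\|p_j-\Psi_\beta\|^2\le\sum_j\pi_j\|p_j-z\|^2=\sum_j2\pi_j(1-a_j)\le\sum_j\pi_j(a_j^{-2}-1)\ .$$
The Cauchy--Schwarz inequality and \eqref{ratio} yield
$$\|D\Psi_\beta\|_1\le\beta\,(Z_{\beta-2}/Z_\beta-1)\le8d_i\ .$$
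The gradient of $\log Z_\beta$ has norm at most $\beta(Z_{\beta-2}/Z_\beta)^{1/2}\le2\beta$. So the derivative of the cut-off contributes an operator of rank one and norm at most $48\cdot2^m$. Altogether
$$\|D\Psi\|_1\le24\Lambda/m+48\cdot2^m\ .$$
This is at most $\eps L$ if we choose first $m$ and then $L$ large.

Finally let $z=\xi(\sigma,\tau)$ with $\ell(\sigma)\le L$. By Lemma \ref{net}, for large $L$ there is $j$ with $\vartheta_j=1$ and $a_j\ge e^{-C/L}$. Then $Z_{\beta_m}\ge e^{-\beta_mC/L}\ge e^{-\Lambda}$ once $L\ge12\cdot2^mC$, so the cut-off equals $1$. By convexity and \eqref{ratio},
$$\langle\Psi_\beta(z),z\rangle=Z_{\beta+1}/Z_\beta\ge(Z_\beta/Z_{\beta-2})^{1/2}\ge e^{-1/4}$$
for each $\beta=\beta_i$ with $i\ge1$. Hence $\|\Psi(z)\|\ge1/2$.
\end{proof}

\subsection{Differential forms}

We fix $0<\delta\le1$, an integer $R\ge2$, and a multiple $N$ of $R$. The hyperplanes $\tau_i\in\frac1N\Z$ and $\tau_i-\tau_j\in\frac1N\Z$ cut $\Delta^n$ into simplices congruent to $\frac1N\Delta^n$, which we call \emph{alcoves}. They define a subdivision of $Y_x$.

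Let $B$ be an algebra. A \emph{form} on $Y_x$ is a collection of smooth $B_x$-valued differential forms on the closed alcoves which agree on common faces. For a space $T$ over $\bX$, a \emph{family} over $T$ assigns to each point of $T$ a form on the corresponding fibre. We require the coefficients and their $\tau$-derivatives to be jointly continuous in the point of $T$, in $\sigma$, and in $\tau$. All operators below preserve families.

For a cell $\sigma$ let $E_\sigma:=\R^{n+1}$, with orthonormal basis $e_0,\dots,e_n$. Let $\pi$ map $e_i$ to the tangent vector $\partial_i$. At the point $\tau$ we give $E_\sigma$ the Hilbert norm
$$|u|_\tau^2:=|u|^2+\|D\xi(\pi u)\|^2\ .$$
The extra generator $e_0$ makes the simultaneous shift of all times a vector of bounded length. For a homogeneous form we let $|\omega|_{\sigma,\tau}$ be the supremum of $\|\omega(\pi u_1,\dots,\pi u_k)\|$ over all $|\cdot|_\tau$-orthonormal frames.

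With $\nu:=\sum_{i=1}^n(1+\tau_i)$ and $\kappa(\nu):=\frac14\int_0^\nu\log(1+y/R)\,dy$ we define the weight
$$W(\sigma,\tau):=\sum_{i=1}^n(2C_1+\delta l_i)(1+\tau_i)+4\delta|ov_n|+\kappa(\nu)\ .$$
The last term will only be needed in Lemma \ref{smooth}. We set
$$\|\omega\|:=\sup e^{-W(\sigma,\tau)}|\omega|_{\sigma,\tau}\ ,$$
where the supremum runs over all degrees, cells and closed alcoves. Only the term $4\delta|ov_n|$ is not invariant. So an arrow $g$ acts with norm at most $e^{4\delta|g|}$.

Let $\varphi:=\varphi_{1/R}$, and define
$$h\omega:=-\int_0^{1/R}\iota_{\partial/\partial s}(\varphi_\bullet^*\omega)\,ds\ .$$
Subdivide $[0,1/R]\times\Delta^n$ into alcoves by treating $s$ as a further coordinate. Then $\varphi_\bullet$ maps alcoves affinely into alcoves, and each alcove projects onto an alcove of $\Delta^n$. Hence $\varphi^*$ and $h$ preserve forms, and $dh+hd=1-\varphi^*$.

\begin{lem}\label{flow}
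There is a constant $C_2$, depending only on $\delta$, such that $\|h\|\le C_2/R$ and
\begin{equation}\label{phi}
e^{-W}|\varphi^*\omega|_{\sigma,\tau}\le C_2\,e^{-\delta\ell/2R-\delta|ov_n|}\,(1+n/2R)^{-n/4R}\,\|\omega\|\ .
\end{equation}
\end{lem}
\begin{proof}
Let $0<s\le1/R$ and suppose that $\tau_j\le s\le\tau_{j+1}$. Then $\varphi_s(\sigma,\tau)$ is a point $\tau'$ of the cell $\sigma'=(v_j,\dots,v_n,o)$. We keep the indices of the surviving jumps. The new jump gets the index $*$, and $l_*=1+|ov_n|$. The derivative of $\varphi_s$ lifts to the map $M:E_\sigma\to E_{\sigma'}$ given by
$$e_0\mapsto e_0'-l_*e_*'\ ,\qquad e_i\mapsto0\quad(1\le i\le j)\ ,\qquad e_i\mapsto e_i'\quad(i>j)\ .$$
Embed $(E_{\sigma'},|\cdot|_{\tau'})$ isometrically into $E_{\sigma'}\oplus H_x$. By \eqref{shift}, $M$ becomes
$$u\mapsto\big(Mu,\ D\xi(\sigma,\tau-s\one)(\pi u)\big)\ .$$
On $(E_\sigma,|\cdot|_\tau)$ this is the sum of a contraction, an operator of rank one and norm at most $l_*$, and the operator
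$$K:=\big(D\xi(\sigma,\tau-s\one)-D\xi(\sigma,\tau)\big)\pi\ .$$
By Lemma \ref{deriv} we have $\|K\|_1\le C_1s(n+1)$. By Weyl's inequalities the first singular value of $M$ is at most $1+l_*+s_1(K)$, and the $(i+1)$-st is at most $1+s_i(K)$. So all exterior powers of $M$ have norm at most $(1+l_*)e^{2C_1s(n+1)}$.

Each factor $1+\tau_i$ in $W$ decreases by at least $s$, or disappears. The new factor is at most $2$. Since $\kappa$ is convex and $n\le\nu\le2n$, we get
$$W(\sigma',\tau')-W(\sigma,\tau)\le-s(2C_1n+\delta\ell)+4C_1+2\delta l_*-4\delta|ov_n|-sn\,\kappa'(n/2)+2\kappa'(2n+2)\ .$$
Combining the two estimates gives, with $C$ depending only on $\delta$,
$$e^{-W}|\varphi_s^*\omega|_{\sigma,\tau}\le C(1+\ell/R)^{1/2}\,e^{-\delta s\ell-\delta|ov_n|}\,(1+n/2R)^{-sn/4}\,\|\omega\|\ .$$
For $s=1/R$ this implies \eqref{phi}.

The velocity of $s\mapsto\varphi_s(\sigma,\tau)$ is $-\pi e_0'$, and $|e_0'|_{\tau'}\le1+C_1$. So the integrand of $h\omega$ satisfies the same estimate with another constant. It remains to note that $(1+\ell/R)^{1/2}\int_0^{1/R}e^{-\delta s\ell}ds$ is at most $1/R$ times a constant depending on $\delta$.
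\end{proof}

We say that an operator has \emph{finite rank} if it is a finite sum of operators $\omega\mapsto\omega_0\lambda(\omega)$. Here $\omega_0$ is a scalar family over $\bX$ with $\|\omega_0\|$ and $\|d\omega_0\|$ bounded. The map $\lambda$ is fibrewise, bounded and $B$-linear, and sends families to continuous sections of $B$.

The iterate $\varphi^R$ is constant on each $Y_x$. So $(\varphi^*)^R$ has finite rank, and its image consists of the constant functions. The bounded operator $h_\infty:=h\sum_{j<R}(\varphi^*)^j$ satisfies
\begin{equation}\label{hinf}
dh_\infty+h_\infty d=1-(\varphi^*)^R\ .
\end{equation}
We also need a parametrix of small norm. Let $\delta$ and $R$ be fixed.

\begin{lem}\label{smooth}
For all sufficiently large $N$ there are bounded operators $h'$ and $k$, of degrees $-1$ and $0$, such that
$$dh'+h'd=\varphi^*-k\ ,\qquad\|h'\|\le C_2/R\ .$$
Moreover, there are operators $k_j$ of finite rank with $\|k-k_j\|+\|d\circ(k-k_j)\|\to0$.
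\end{lem}
\begin{proof}
We use Dupont's contraction \cite{Dup}, \cite[Sec.~3]{Get}. Let $I=(i_0,\dots,i_j)$ run through the faces of a simplex with barycentric coordinates $t_i$. Let $h^i$ be the homotopy operator of the linear contraction to the vertex $i$, and put
$$\omega_I:=j!\sum_a(-1)^at_{i_a}\,dt_{i_0}\cdots\widehat{dt_{i_a}}\cdots dt_{i_j}\ ,\qquad
\Pi:=\sum_I\omega_I\int_I\ ,\qquad S:=\sum_I\pm\,\omega_I\,h^{i_j}\cdots h^{i_0}\ .$$
For suitable signs, $dS+Sd=1-\Pi$, and both operators commute with restriction to faces. We apply them on every alcove and put $k:=\Pi\varphi^*$ and $h':=S\varphi^*$.

We first use Euclidean comass norms on an alcove of an $n$-cell. There $|dt_i|\le\sqrt2N$, so wedging with $\omega_I$ has norm at most $j!(\sqrt2N)^j$. The edge between the vertices $i<i'$ has length $\sqrt{i'-i}/N$, so $I$ has volume at most $2^n/(j!N^j)$. Up to sign, $h^{i_j}\cdots h^{i_0}\omega$ at a point $y$ is obtained by integration over the join of $y$ and $I$, while the remaining arguments are multiplied by factors in $[0,1]$. This join has volume at most $\sqrt n\,2^n/((j+1)!N^{j+1})$. Consequently there is an absolute constant $C$ such that the sums of the norms of all terms of $\Pi$, $NS$ and $N^{-1}d\Pi$ are at most $C^{n+1}$.

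Next we compare norms. The map $\pi$ is a contraction plus an operator of rank one and norm $\sqrt n$, so $|\omega|_{\sigma,\tau}\le(1+\sqrt n)|\omega|_{\mathrm{Eucl}}$. Lifting $\partial/\partial\tau_i$ to $l_ie_i$ and using Lemma \ref{deriv}, we get $|\omega|_{\mathrm{Eucl}}\le e^{C_1(n+1)}\prod_il_i\cdot|\omega|_{\sigma,\tau}$. Here $\prod_il_i\le(8R/\delta)^ne^{\delta\ell/8R}$. On an alcove $W$ varies by at most $((2C_1+\delta)\ell+n\kappa'(2n))/N$. For large $N$ the exponential of this number is at most $e^{\delta\ell/8R}(1+n/2R)^{n/8R}$.

We combine this with \eqref{phi}. On the cell $\sigma$, the sums of the weighted norms of all terms of $k\omega$, $Nh'\omega$ and $N^{-1}dk\omega$ are at most $\|\omega\|$ times
\begin{equation}\label{tail}
C_3^{\,n+1}\,(1+n/2R)^{-n/8R}\,e^{-\delta\ell/4R-\delta|ov_n|}\ ,
\end{equation}
where $C_3$ depends on $\delta$ and $R$, but not on $N$. This expression is bounded, and tends to zero as $\ell+|ov_n|\to\infty$. In particular $k$ is bounded and $\|h'\|=O(1/N)$.

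Now fix $N$. The simplices $I$ of the subdivision form an \'etale space over $\bX$. By Lemma \ref{vertex}, those which lie in cells with $\ell+|ov_n|\le j$ form a compact subset. Choose a compactly supported continuous function $f_j$, with values in $[0,1]$, which is $1$ on this subset. Put $k_j:=\sum_If_j(I)\,\omega_I\int_I\varphi^*$. The convergence follows from \eqref{tail}.

To see that $k_j$ has finite rank, write $f_j$ as a finite sum of squares of functions supported in local sections. For a simplex $I$ of fixed dimension, the pointwise norms of $\omega_I$ and $d\omega_I$ on $n$-cells grow at most polynomially in $n$. Since $W\ge\delta n$, their weighted norms are bounded.
\end{proof}

\section{The isomorphism theorem}\label{iso}

\subsection{Vanishing of the Euler class}

Let $A$ be a separable algebra.

\begin{theorem}\label{vanish}
The Euler class $\mathrm{eu}:\cH_0(A)\to\cH_0(A\otimes Q)$ is zero.
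\end{theorem}
\begin{proof}
By split exactness we can replace $A$ by $A\oplus C(\bX)$, and so assume that $A$ is unital. We put
$$B:=A\otimes Q\ ,\qquad \cB:=\cA^+(G,B)\ ,\qquad \cR:=\cA^+(G,A\otimes\widetilde Q)\ .$$
Again by split exactness, it suffices to show that
\begin{equation}\label{goal}
[ep]=[ep_-]\quad\text{in }K_0(\cR)
\end{equation}
for every idempotent matrix $e$ over $\cA^+(G,A)$. After replacing $A$ by a matrix algebra, $e$ lies in $\cA^+(G,A)$.

Approximate $e$ by a compactly supported element $e'$ with $\|e'^2-e'\|<1/4$. For small $\delta$ this inequality persists in the algebra norm obtained by multiplying sections by $e^{4\delta|g|}$. By holomorphic functional calculus we can therefore assume that $e$ comes from an idempotent in this weighted completion. We fix such a $\delta$, and let $C_e\ge1$ bound the weighted norm of $e$.

\emph{The module.} The parameters $R$, $N$ and $\theta>0$ will be chosen below. On $B$-valued forms we use the norm $\|\omega\|_\theta:=\max(\|\omega\|,\theta\|d\omega\|)$, for which $d$ is bounded. Writing $[-,-]$ for the graded commutator, we have for homogeneous operators
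\begin{equation}\label{graph}
\|T\|_\theta\le\|T\|+\theta\|[d,T]\|\ .
\end{equation}
Consider pairs $(\omega,\omega')$ of families with bounded norms, where $\omega$ is a compactly supported family over $G$ (via $r$) and $\omega'$ is a family over $\bX$. Let $\cE$ be the completion of the space of these pairs in the norm
$$\big\|g\mapsto\|\omega(g)\|_\theta\big\|_\cA+\sup_x\|\omega'(x)\|_\theta\ .$$
The convolution formulas of $\cA^+$ make $\cE$ a right $\cR$-module. They also define a left action of $e$, in which arrows act both on $Y$ and on $B$. For example,
$$(e\omega)(g)=\int e(g')\,g'\big(\omega(g'^{-1}g)\big)\,dg'$$
on the first summands. Since $\cA$ is unconditional, $e$ acts with norm at most $C_e$, whatever $R$, $N$ and $\theta$ are. For the same reason, a fibrewise $B$-linear operator acts on $\cE$ with norm at most its $\|\cdot\|_\theta$-norm. It commutes with $e$ if it is equivariant and commutes with left multiplication by $A$. The constant functions form a submodule $\cB$ of $\cE$ which is preserved by $e$.

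We grade $\cE$ by $(-1)^{\deg}\gamma$. For a map $\eta$ as in Proposition \ref{eta}, we consider the odd operators
$$\mathbf b:=(-1)^{\deg}\,b\ ,\qquad \mathbf c:=(-1)^{\deg}\,c(\eta)\ .$$
They commute with $e$, and $\mathbf c^2=\|\eta\|^2$. The operator $\mathbf b$ anticommutes with $d$, $h$ and $h'$, and by \eqref{anti} also with $\mathbf c$.

Fix a function $\chi$ of $b^2$, with values in $[0,1]$, which equals $1$ on $[0,1/2]$ and vanishes at $1$. It is an invariant central element of $Q$. If $T=\omega_0\lambda$ has finite rank, then $\chi T$ is a finite map on $\cE$. Indeed, it is the composition of $\lambda:\cE\to\cB\subseteq\cR$ with the map $\cR\to\cE$ which sends $1$ to $(0,\omega_0\chi)$.

\begin{lem}\label{wedge}
If $D\eta=K\circ D\xi$ with $\|K\|_1\le\eps R$ everywhere, then $\|[d,\mathbf c]\|\le\eps R$.
\end{lem}
\begin{proof}
Up to sign, $[d,\mathbf c]$ is the wedge product with $c(D\eta)$. At a given point write $K=\sum_js_j\langle u_j,-\r\rangle u_j'$ with unit vectors $u_j,u_j'$ and $\sum s_j\le\eps R$. Then $c(D\eta)=\sum_js_j\,\alpha_j\,c(u_j')$, where $\alpha_j:=\langle u_j,D\xi(-)\rangle$ satisfies $|\alpha_j|_{\sigma,\tau}\le1$. We have $|\alpha_j\wedge\omega|_{\sigma,\tau}\le|\omega|_{\sigma,\tau}$, because an orthonormal frame can be rotated so that $\alpha_j\circ\pi$ vanishes on all but one of its vectors.
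\end{proof}

\emph{A family of operators.} Choose $\lambda_0\ge1$ and an integer $M$ such that
\begin{equation}\label{choice}
C_e^2\,C_2\max\big(4\lambda_0^{-2},\,e^{-\delta M/2}\big)\le1/8\ .
\end{equation}
Let $0<\eps<1$. Proposition \ref{eta}, applied with $\eps/M$ and $L=MR$, provides an integer $R$ and a map $\eta$. This map satisfies the hypothesis of Lemma \ref{wedge}, and $\|\eta\|\ge1/2$ on the cells with $\ell\le MR$. Choose $N$, $h'$ and $k$ as in Lemma \ref{smooth}, and put $a:=(R\sqrt\eps)^{-1}$.

For $0\le\lambda\le\lambda_0$, $0\le s\le1$ and $\mu\ge1$ we put $h_s:=h+sh'$ and define the odd operator
$$F(\lambda,s):=a\,d+a^{-1}eh_se+\lambda\mathbf c+\mu\mathbf b$$
on $e\cE$. With $m:=1+\lambda^2\|\eta\|^2+\mu^2b^2$ we calculate
\begin{gather}\label{Fsq}
F(\lambda,s)^2=m-(1-s)\,e\varphi^*e-s\,eke+\mathrm{Err}\ ,\\
\mathrm{Err}:=a^{-2}(eh_se)^2+\lambda a\,[d,\mathbf c]+\lambda a^{-1}e[\mathbf c,h_s]e\ .\notag
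\end{gather}
For the norm $\|\cdot\|$ we have
$$\|a^{-1}h_s\|\le2C_2\sqrt\eps\ ,\quad\|a[d,\mathbf c]\|\le\sqrt\eps\ ,\quad\|\mathbf c\|\le1\ ,\quad\|m^{-1}\|\le1\ ,\quad\|(1-\chi)m^{-1}\|\le2\mu^{-2}\ .$$
If $\lambda=\lambda_0$, then $m\ge\lambda_0^2/4$ on the cells with $\ell\le MR$. By \eqref{phi} and \eqref{choice} we then also have $C_e^2\|m^{-1}\varphi^*\|\le1/8$.

All these operators have bounded commutators with $d$. The commutators are bounded independently of $\lambda$, $s$ and $\mu$, and the one for $(1-\chi)m^{-1}$ is $O(\mu^{-2})$. By \eqref{graph} we can choose $\theta$ so small that all these bounds, multiplied by $2$, hold for $\|\cdot\|_\theta$.

It follows that $\|\mathrm{Err}\|\le C\sqrt\eps$ on $e\cE$, where $C$ only depends on $C_e$, $C_2$ and $\lambda_0$. We fix $\eps$ such that $\|m^{-1}\mathrm{Err}\|\le1/4$. This determines $R$, $N$ and $\theta$. Finally we take $\mu$ so large that
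$$4\mu^{-2}C_e^2\big(\|k\|_\theta+\|(\varphi^*)^R\|_\theta\big)\le1/4\ .$$

By Lemma \ref{smooth}, $\chi\,eke$ is a norm limit of finite maps. The operator $m^{-1}(1-\chi)eke$ has norm at most $1/4$. Suppose that $s=1$ or $\lambda=\lambda_0$. Then \eqref{Fsq} shows that $m^{-1}F(\lambda,s)^2$ is the sum of the identity, an operator of norm at most $3/4$, and a limit of finite maps. So $F(\lambda,s)$ is Fredholm along the path from $(0,1)$ through $(\lambda_0,1)$ to $(\lambda_0,0)$. At the endpoint the term containing $k$ is absent, and $F(\lambda_0,0)$ is invertible. Lemma \ref{index} gives
\begin{equation}\label{zero}
\ind F(0,1)=0\ .
\end{equation}

\emph{The index at the starting point.} Let $\lambda=0$. Let $h''$ lie on the segment between $h+h'$ and $h_\infty$. By \eqref{hinf} we have $[d,h'']=1-k''$, where $k''$ lies on the segment between $k$ and $(\varphi^*)^R$. Hence
$$\big(a'd+a'^{-1}eh''e+\mu\mathbf b\big)^2=m-ek''e+a'^{-2}(eh''e)^2\ .$$
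Starting from $F(0,1)$, we first increase $a'$ from $a$ until the last term has norm at most $1/8$ for all such $h''$. We then move $h''$ to $h_\infty$. As before, this is a path of Fredholm operators. Call its endpoint $F_\infty$.

The operators $d$ and $h_\infty$ vanish on $e\cB$, so $F_\infty$ restricts there to $\mu b$. The operator $(\varphi^*)^R$ takes values in $\cB$, so $F_\infty$ is invertible on $e\cE/e\cB$. Thus $\ind F(0,1)$ is the Euler characteristic of the complex
$$b:ep_+\cB\to ep_-\cB\ .$$
Multiplication by $\rho+b$ identifies this complex with $p_-:ep\cB\to ep_-\cB$. Since $p$ and $p_-$ agree modulo $Q$, its inclusion into $p_-:ep\cR\to ep_-\cR$ is a quasi-isomorphism. Hence $\ind F(0,1)=[ep]-[ep_-]$, and \eqref{goal} follows from \eqref{zero}.
\end{proof}

\subsection{The assembly map}

Let $A$ be a separable $G$-$C^*$-algebra.

\begin{theorem}\label{main}
The assembly map $\mu_\cA:\Ktop_*(G;A)\to K_*(\cA(G,A))$ is an isomorphism.
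\end{theorem}
\begin{proof}
Let $\sN$ be weakly contractible. The Euler class on $\cH_0(\sN)$ is injective by Proposition \ref{inj}, and zero by Theorem \ref{vanish}. Hence $\cH_0(\sN)=0$. Applying this to the suspension we get $\cH_1(\sN)=0$. So $\mu_\cA$ is an isomorphism for $\sN$.

By Theorem \ref{known} and Lemma \ref{exact}, the algebras for which $\mu_\cA$ is an isomorphism form a localizing subcategory of $KK^G$. It contains the proper and the weakly contractible algebras. By Theorem \ref{known}(2) it is all of $KK^G$.
\end{proof}

\subsection{Applications}\label{appl}

Let $M$ be a uniformly discrete metric space of bounded geometry, with Rips complexes $P_r(M)$. Let $\mathbb K$ denote the compact operators on $\ell^2(\mathbb N)$. Consider matrices $(T_{mn})_{m,n\in M}$ of finite propagation with uniformly bounded entries in $\mathbb K$. We let $\cR^1(M)$ be the completion of this algebra in the norm
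$$\sup_m\sum_n\|T_{mn}\|+\sup_n\sum_m\|T_{mn}\|\ .$$

\begin{kor}
The coarse assembly map $\operatorname{colim}_rK^{\mathrm{lf}}_*(P_r(M))\to K_*(\cR^1(M))$ is an isomorphism.
\end{kor}
\begin{proof}
Put $A:=\ell^\infty(M,\mathbb K)$. By \cite[Sec.~3, 4]{STY} the coarse groupoid of $M$ has the form $\beta M\rtimes G'$, with $G'$ second countable, Hausdorff and \'etale. Moreover, the left-hand side is $\Ktop_*(\beta M\rtimes G';A)\cong\Ktop_*(G';A)$. The map in question is the $L^1$-assembly map of the coarse groupoid with coefficients in $A$.

Consider pairs of separable invariant subalgebras $A_i\subseteq A$ and $C(X_i)\subseteq\ell^\infty(M)$ with the following properties. The algebra $C(X_i)$ contains the continuous functions on the unit space of $G'$, it multiplies $A_i$ into itself, and it contains the function $m\mapsto\|a(m)\|$ for every $a$ in $A_i$. These pairs form a countably directed exhaustion of $A$.

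The algebras $L^1(X_i\rtimes G',A_i)$ are closed subalgebras of $\cR^1(M)$ and exhaust it. We also have $\Ktop_*(X_i\rtimes G';A_i)\cong\Ktop_*(G';A_i)$, compatibly with assembly \cite[Sec.~1.3]{ParO}. Both sides of the assembly map are therefore the colimits of the corresponding groups for $(X_i\rtimes G',A_i)$, to which Theorem \ref{main} applies.
\end{proof}

Let $\mathcal G$ be the holonomy groupoid of a foliated manifold, and assume that it is Hausdorff.

\begin{kor}
The assembly map $\Ktop_*(\mathcal G;A)\to K_*(L^1(\mathcal G,A))$ is an isomorphism for every separable $\mathcal G$-$C^*$-algebra $A$.
\end{kor}
\begin{proof}
The groupoid $\mathcal G$ is equivalent to its restriction to a complete transversal, which is \'etale. The Bost conjecture is invariant under equivalence of groupoids \cite{ParI}.
\end{proof}

Let $G$ be a second countable locally compact group with the rapid decay property. This means that there are a continuous length function $l$ and a constant $k$ such that the reduced $C^*$-norm on $C_c(G)$ is bounded by a multiple of $\|f\|_k:=\|(1+l)^kf\|_2$.

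\begin{kor}
The Baum--Connes assembly map $\Ktop_*(G)\to K_*(C^*_r(G))$ is an isomorphism.
\end{kor}
\begin{proof}
We follow Lafforgue's argument. The group $G$ is unimodular \cite{JS}, so a multiple of $\|\cdot\|_k$ is submultiplicative. It defines an unconditional completion $\cA(G)$ which maps to $C^*_r(G)$. If $f$ is a matrix over $C_c(G)$ supported where $l\le c$, then
$$\|f^n\|_k\le(1+nc)^k\,\|f^{n-1}\|_{C^*_r}\,\|f\|_2\ .$$
So $f$ has the same spectral radius in both completions. By density, a matrix over the unitization of $C_c(G)$ which is invertible over $C^*_r(G)$ is then invertible over $\cA(G)$. Hence $\cA(G)\to C_r^*(G)$ induces an isomorphism in $K$-theory \cite{Nic}. The Baum--Connes assembly map is the composition of this isomorphism with $\mu_\cA$.
\end{proof}

\end{document}
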